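\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\bS}{\mathbb S}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}\newcommand{\cD}{\mathcal D}\newcommand{\fB}{\mathfrak B}
\newcommand{\sm}{\mathsf m}\newcommand{\sg}{\mathsf g}\newcommand{\st}{\mathsf t}\newcommand{\sz}{\mathsf z}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

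\begin{document}
\title{Spin and energy correlations of non-integrable Ising models:\\ The scaling limit in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $2D$ Ising model with anisotropic nearest neighbor couplings and a weak, even, translation invariant interaction of finite range. No reflection or rotation symmetry is assumed. We prove that its critical spin and energy correlations agree with those of a nearest neighbor model on the triangular lattice, up to multiplicative constants and a power-law error. The boundary conditions are free or plus, the domain may be multiply connected and arbitrarily rough, and the allowed strength of the interaction does not depend on the domain. In every simply connected domain, the energy correlations (and, for plus boundary conditions, all mixed correlations) therefore have a conformally covariant scaling limit, after a linear change of coordinates determined by the interaction.

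The proof is a Renormalization Group (RG) analysis in spin variables. Its main new points are the control of two marginal couplings, which describe a shear of the lattice, and a proof that boundary terms are irrelevant on any boundary.
\end{abstract}

\tableofcontents

\section{Introduction}

The critical correlations of the planar nearest neighbor Ising model have conformally covariant scaling limits \cite{HS,CHI15,CHI21,CIM}. The proofs rely on its free fermion structure, which almost any additional interaction destroys. Universality predicts that the limits survive nonetheless; see \cite{Giu} for a formulation of the problem. We consider the Hamiltonian
\begin{equation}\label{H}
H(\sigma)=-\sum_{l=1}^2J_l\sum_z\sigma_z\sigma_{z+e_l}-\lambda\sum_XV(X)\sigma_X ,
\end{equation}
where $J_1,J_2>0$, $\sigma_X=\prod_{z\in X}\sigma_z$, and $V$ is real, translation invariant, of finite range, and supported on sets of even cardinality. The parameter $\lambda$ is small and of either sign.

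Following a proposal of Pinson and Spencer \cite{Spe}, Giuliani, Greenblatt and Mastropietro \cite{GGM} obtained the scaling limit of the energy correlations in the plane. Antinucci, Giuliani and Greenblatt \cite{AGG} treated truncated energy correlations in cylinders with free boundary conditions, and raised the question of general domains. Boundary spins were studied in \cite{ADTW,CGG}. The strongest result known to us is the recent preprint \cite{OAI}. It proves convergence of mixed spin and energy correlations under two hypotheses: the Hamiltonian has all the symmetries of the square, and the domain is simply connected with $C^2$ boundary. Here we remove both hypotheses.

\paragraph{Main results}
Let $\bS$ be $\Z^2$, a cylinder $\Z_N\times\Z$, or a torus $\Z^2/\Gamma$. Let $\Lambda\subset\bS$ be finite and connected, with $\Lambda=\bS$ on the torus, and put $K=\bS\setminus\Lambda$. Connectivity refers to nearest neighbors, and distances to the sup norm. We call $\Lambda$, with finitely many marked points, \emph{$d$-admissible} if:
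\begin{itemize}
\item all non-zero periods of $\bS$ have length at least $d$;
\item the components of $K$ have diameters and mutual distances at least $d$;
\item the marked points have mutual distances at least $d$, and lie in one component of $\{z:\dist(z,K)\ge d\}$.
\end{itemize}
Nothing is assumed on the shape of the boundary.

For \emph{plus} boundary conditions we set $\sigma=+1$ on $K$ in \eqref{H}. For \emph{free} boundary conditions we fix $R_0$ larger than the $\ell^1$ range of $V$, and keep the terms whose sites can be joined pairwise inside $\Lambda$ by paths of length at most $R_0$. For straight cylinders and for fine discretizations of $C^2$ domains, and a suitable $R_0$, these are all the terms contained in $\Lambda$. The rule excludes couplings across a thin slit, which would form a marginal defect line \cite{Bar}.

We compare \eqref{H} with the following nearest neighbor ferromagnets. For $\tau$ in the upper half-plane, close to the imaginary axis, let
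\begin{equation}\label{Jtau}
\sinh 2J_1^\tau=\frac{|\tau|^2-|\Re\tau|}{\Im\tau},\qquad
\sinh 2J_2^\tau=\frac{1-|\Re\tau|}{\Im\tau},\qquad
\sinh 2J_3^\tau=\frac{|\Re\tau|}{\Im\tau}.
\end{equation}
The coupling $J_3^\tau$ acts along $e_1+e_2$ if $\Re\tau\le0$, and along $e_1-e_2$ otherwise. With free boundary conditions we keep the diagonals of the plaquettes contained in $\Lambda$. This is the critical isoradial model for the embedding $A_\tau z=z_1+\tau z_2$, and we write $\av{\cdot}^*_{\tau;\Lambda}$ for its expectation. At its critical inverse temperature $\beta_0$, the model \eqref{H} with $\lambda=0$ corresponds to $\tau_0=i\sinh 2\beta_0J_1$. Let $\epsilon=\sigma_0\sigma_{e_1}$, let $e^*_\tau$ be its infinite volume expectation in the model $J^\tau$, and let $\cO(y)$ denote the translate of a local function $\cO$ by $y$.

\begin{theorem}\label{main}
Fix $J_1,J_2,V,R_0$. There are $\lambda_0,\kappa>0$ and, for $|\lambda|\le\lambda_0$, numbers
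\[
\beta_c=\beta_0+O(\lambda),\qquad \tau=\tau_0+O(\lambda),\qquad Z_\sigma=1+O(\lambda),
\]
as well as numbers $e(\cO),Z(\cO)$ for each even local function $\cO$, with $Z(\epsilon)=1+O(\lambda)$, such that the following holds. Given $k,m\ge0$, even local functions $\cO_1,\dots,\cO_m$ and $D>0$, there is $C$ such that
\begin{multline}\label{mainbound}
\bigg|\Big\langle\prod_{i=1}^k\sigma_{x_i}\prod_{i=1}^m\big(\cO_i(y_i)-e(\cO_i)\big)\Big\rangle_{\beta_c,\lambda;\Lambda}\\
-Z_\sigma^k\prod_{i=1}^mZ(\cO_i)\,\Big\langle\prod_{i=1}^k\sigma_{x_i}\prod_{i=1}^m\big(\epsilon(y_i)-e^*_\tau\big)\Big\rangle^*_{\tau;\Lambda}\bigg|\le C\,d^{-k/8-m-\kappa}
\end{multline}
for all $d\ge C$ and all $d$-admissible $(\Lambda;x_1,\dots,y_m)$ with $\diam\Lambda\le Dd$, with either free or plus boundary conditions. On a torus it suffices that $Dd$ bounds the diameter of the set of marked points, and $D$ the aspect ratio.

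If $V$ is invariant under reflections in the axes, then $\Re\tau=0$. If $H$ has all the symmetries of the square, then $\tau=i$.
\end{theorem}

The correlations in \eqref{mainbound} are at most of order $d^{-k/8-m}$, so the error is smaller by a power of $d$. The case $k=0$, $m=1$ is included, and $e(\cO)$ is the infinite volume expectation of $\cO$.

Now let $\Omega$ be a bounded domain with finitely many boundary components, none of them a point. Let $\Lambda^a\subset\Z^2$ have the same connectivity, be $(c/a)$-admissible with diameter $O(1/a)$, and be such that $a\Lambda^a\to\Omega$ in the Carath\'eodory sense. Such approximations always exist: take the relevant component of the set of sites whose closed unit cell lies in $\Omega/a$. We write $\av{\cdot}^b_\Omega$, $b\in\{+,\mathrm{free}\}$, for the continuum correlations of \cite{CHI21}. They are conformally covariant, with weights $1/8$ for $\sigma$ and $1$ for $\varepsilon$.

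\begin{corollary}\label{cor}
There are constants $c_\sigma,c_\epsilon\neq0$, depending on $\lambda$ but not on $\Omega$, such that, if $ax_i$ and $ay_i$ converge to distinct points $\bar x_i,\bar y_i$ of $\Omega$, then
\begin{multline*}
\lim_{a\to0}a^{-k/8-m}\Big\langle\prod_i\sigma_{x_i}\prod_i\big(\cO_i(y_i)-e(\cO_i)\big)\Big\rangle_{\beta_c,\lambda;\Lambda^a}\\
=(c_\sigma Z_\sigma)^k\prod_i\big(c_\epsilon Z(\cO_i)\big)\Big\langle\prod_i\sigma(A_\tau\bar x_i)\prod_i\varepsilon(A_\tau\bar y_i)\Big\rangle^b_{A_\tau\Omega}
\end{multline*}
in each of the following cases:
\begin{enumerate}
\item $\Omega$ is simply connected and $b=+$;
\item $\Omega$ is simply connected, $b=\mathrm{free}$ and $k=0$;
\item $H$ has the symmetries of the square, and $\Omega,b,k$ are arbitrary.
\end{enumerate}
\end{corollary}

The shear cannot be avoided. If $\lambda V$ is a positive coupling on one family of diagonals, then \eqref{H} is itself a triangular model with $\Re\tau\ne0$. The proof in \cite{AGG}, where the comparison model is rectangular, uses the reflection invariance of the kernels, so this symmetry of $V$ should be read as a hypothesis there.

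\paragraph{Method of proof and comparison with previous works}
We do not use the Grassmann expansion of \cite{GGM,AGG}. As in \cite{OAI}, effective potentials are bounded functions of the spins, and an RG step consists of conditional averaging in the critical nearest neighbor model, followed by a cluster expansion. That scheme, and the use of the inequality of \cite{DSS} in the presence of frozen spins, are due to \cite{OAI}. We prove everything we need from it. Three further ingredients are required.

First, without symmetry, operators of dimension two do not cancel. We identify them by writing any bounded even observable exactly as a signed mixture of planar ferromagnets, whose mutual influence is a fermionic determinant. An approximate mixture of a different kind appears in \cite{OAI}. The determinant is bounded using Smirnov's integral of the square \cite{Smi} and its maximum principle on general planar graphs \cite{Che}.

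Second, the two marginal couplings do not tend to zero, and they could drift. We show that they can be read off from ratios of partition functions on tori. These ratios are explicit for the models \eqref{Jtau}, whose flow therefore stays bounded. A shooting argument in the style of \cite{BS} then matches the flow of \eqref{H} with one of these flows.

Third, on a rough boundary we cannot compare with a half-plane. We bound the influence of each boundary block by its effect on the magnetization in the bulk, in the spirit of \cite{DM}. That effect is a change of conformal radius, and the sum over blocks is small by Beurling's estimate.

\paragraph{Generalizations and perspectives}
Some limitations remain. Our $\kappa$ is small and not explicit, the constant $C$ depends on $D$, and we do not prove analyticity in $\lambda$; in the cylinder, \cite{AGG} gives a sharper error and analyticity. Theorem \ref{main} covers spin correlations with free boundary conditions, and multiply connected domains, for every $V$. To extend Corollary \ref{cor} to these cases one needs the corresponding limit theorem for the nearest neighbor isoradial model, which we do not prove.

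\paragraph{Summary and roadmap}
Section \ref{s2} states the estimates on the nearest neighbor model and represents the generating function. Section \ref{s3} constructs the flow and fixes $\beta_c$ and $\tau$. Section \ref{s4} proves the main results. The nearest neighbor estimates are proved in the appendices.

\section{Representation of the generating function}\label{s2}

\subsection{The non-interacting theory}

Let $Q(x,r)$ be the square of radius $r$ about $x$, and $Q_r=Q(0,r)$. The norm $\|F\|$ of a function of the spins is its sup norm. Let $\mu$ be the infinite volume measure with the critical couplings $\beta_0J_l$.

A \emph{background} $\fB$ consists of $\bS$, a frozen set $K$ on which $\sigma=+1$, and signs $s_e=\pm1$ on the edges. The \emph{bond variables} are $\eta_e=s_e\sigma_z\sigma_{z'}$ for $e=zz'$, and $\mu_\fB\propto\exp\sum_e\beta_0J_e\eta_e$. A gauge transformation flips some free spins and the adjacent signs. A plaquette is \emph{frustrated} if the product of its signs is $-1$. We denote by $P_Y$ the conditional expectation that resamples the free spins at the sites of $Y$ all of whose neighbors lie in $Y$. We put $P_R=P_{Q_R}$.

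We use the FKG, GKS and GHS inequalities, the coupling with the FK model (whose law we denote by $\phi$), and the following three results. The first two hold on any periodic isoradial graph with critical weights.
\begin{itemize}
\item[(F1)] \cite{DLM} In $Q_{2r}\setminus Q_r$, with any FK boundary conditions, an open circuit and a dual circuit each exist with probability at least $c>0$. Hence crossings of $Q_R\setminus Q_r$ have probability at most $C(r/R)^c$.
\item[(F2)] \cite[Theorems 1.1 and 1.3]{CIM} For Carath\'eodory approximations of a bounded simply connected domain with plus boundary conditions, $a^{-k/8}\av{\sigma_{x_1}\cdots\sigma_{x_k}}$ converges to $c_\sigma^k$ times the continuum correlation in the isoradial embedding. The same holds for $k=2$ in the plane. For $k=1$ the limit is proportional to $\rad^{-1/8}$, where $\rad$ is the conformal radius. With (F1) this gives $\phi(Q_r\leftrightarrow\partial Q_R)\asymp(r/R)^{1/8}$.
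\item[(F3)] \cite[Theorem 1.1]{DSS} For a finite ferromagnet, a site $o$, a real field $g$, and a field $h$ with values in $[0,\infty]$, one has $\av{\sigma_o}_{g+h}-\av{\sigma_o}_{g-h}\le\av{\sigma_o}_{h}-\av{\sigma_o}_{-h}$.
\end{itemize}

\begin{lemma}\label{mix}
(a) If $s\equiv1$ and $K$ is arbitrary, the laws of the spins in $Q_r$ under any two boundary conditions on $\partial Q_{2r}$ have density ratio at most $C$.

(b) If $K\cap Q_R=\emptyset$, the signs are arbitrary and $F$ is supported in $Q_r$, then $\osc P_RF\le C(r/R)^c\|F\|$.
\end{lemma}

\begin{proposition}[Bulk]\label{bulk}
(a) There are linear functionals $\sm(F)\in\R$ and $\sg(F),\st(F)\in\R^2$ on even local functions. They vanish on constants and are unchanged by each $P_Y$. Moreover $\sm,\st$ are translation invariant, $\sg(F(x))=\sg(F)+\sm(F)x$, and $\sm$ is non-zero on each nearest neighbor bond variable. If $F$ is supported in $Q_r$ and $R\ge Cr$, then $|\sm(F)|\le Cr\|F\|$, $|\sg(F)|+|\st(F)|\le Cr^2\|F\|$, and
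\[
\|P_RF-\mu(F)\|\le C\Big(\frac{|\sm(F)|}R+\frac{|\sg(F)|+|\st(F)|}{R^2}+\frac{r^3}{R^3}\|F\|\Big).
\]
This part holds on every critical periodic isoradial graph.

(b) There is a linear functional $\sz$ on odd local functions, unchanged by each $P_Y$, with $\sz(\sigma_0)=1$. For $F,r,R$ as above, $|\sz(F)|\le Cr^{1/8}\|F\|$ and
\[
\|P_RF\|\le C\big(|\sz(F)|R^{-1/8}+(r/R)^{1/8+c}\|F\|\big).
\]
\end{proposition}

\begin{proposition}[Edge]\label{edge}
There are $C,c_0>0$ with the following property. For each $B$ there is $r_0$ such that, if $r\ge r_0$, $Cr\le R\le Br$, $s\equiv1$, and no component of $K$ is contained in $Q_R$, then
\[
\sum_b\ \sup_{F}\ \osc P_RF\le C(r/R)^{1/4}.
\]
Here $b$ runs over the squares $Q(x,2r)\subset Q_{c_0R}$, $x\in r\Z^2$, that meet $K$, and $F$ over the functions supported in $b$ with $\|F\|\le1$.
\end{proposition}

On a torus $\Z^2/\Gamma$, let $Z^\alpha$ be the partition function with the twist $\sigma_{z+\gamma}=\alpha(\gamma)\sigma_z$, for $\alpha\in\mathrm{Hom}(\Gamma,\pm1)$. It makes sense for any even Hamiltonian. We use the two tori with periods $N(1,0)$ and $N(u,v)$, where $u\in\{0,\frac12\}$, $v$ is a fixed large integer and $N$ is even.

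\begin{proposition}[Tori]\label{torus}
There is a vector $\Theta_N=(\Theta^0_N,\Theta^1_N,\Theta^2_N)$, each component being a ratio of two linear combinations of the four $Z^\alpha$ of one of these tori, such that for $\tau$ near $\tau_0$:

(a) At $J^{\tau_0}$ the denominators are at least $c\sum_\alpha Z^\alpha$.

(b) $\Theta_N(J^\tau)\to(0,f(\tau))$ as $N\to\infty$, where $f$ is a local diffeomorphism into $\R^2$. The one-sided derivatives in $\tau$ are bounded uniformly in $N$ and converge to those of $(0,f)$.

(c) If $\xi$ is a direction in the space of the three couplings, transversal to the critical surface at $J^\tau$, then $N^{-1}\partial_\xi\Theta_N\to(\gamma,0,0)$ with $\gamma\neq0$.
\end{proposition}

\subsection{The interacting theory}\label{s22}

A \emph{polymer} at scale $\ell$ is a finite connected union $X$ of squares of radius $\ell$. Its size is $|X|=\#X/\ell^2$. A \emph{potential} is a family $W=(W_X)$ of functions of the spins in $X$, and $e^W$ stands for $\exp\sum_XW_X$. We put
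\[
\|W\|^{(q)}=\sup_z\sum_{X\cap Q(z,\ell)\ne\emptyset}e^{q|X|}\|W_X\|,\qquad\|W\|=\|W\|^{(1)}.
\]
Fix a large integer $L$. The set $X^+=X+Q_{L\ell}$ is a polymer at scale $L\ell$. Since $X$ lies within distance $C\ell$ of a tree of length $C\ell|X|$,
\begin{equation}\label{shrink}
|X^+|\le C+C|X|/L .
\end{equation}

\begin{lemma}\label{T}
In any background whose periods are large compared with $L\ell$, there is a map $T$ from potentials at scale $\ell$ to potentials at scale $L\ell$. It is analytic on a ball whose radius depends only on $L$, and
\[
\mu_\fB(e^W)=\mu_\fB(e^{T(W)}),\qquad\|T(W)\|^{(2)}\le C_L\|W\|.
\]
Its linear part is $\sum_{X^+=Y}P_YW_X$. The term $T(W)_Y$ depends only on the background in $Y$ and on the $W_X$ with $X^+\subset Y$. The map preserves reality and commutes with translations, gauge transformations and, away from $K$, spin flip.
\end{lemma}

\begin{proof}
Expand $\prod_X(1+(e^{W_X}-1))$, and group the factors into connected families according to the overlaps of the sets $X^+$. Let $\mathcal K(Y)$ be $P_Y$ applied to the sum of the connected products with $\bigcup X^+=Y$. By the Markov property, $\mu_\fB(e^W)$ is the expectation of $\sum\prod_i\mathcal K(Y_i)$, where the sum is over families of disjoint polymers.

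By \eqref{shrink}, the sum of $e^{5|X^+|}\|e^{W_X}-1\|$ over those $X^+$ meeting a given square of radius $L\ell$ is at most $CL^2\|W\|$. Any polymer $Y$ is covered by $C|Y|$ such squares. The tree-graph bound thus gives $\|\mathcal K\|^{(4)}\le C_L\|W\|$. For each spin configuration, take the logarithm of the polymer sum by the cluster expansion \cite{KP}, and let $T(W)_Y$ be the sum of the clusters with union $Y$. The expansion converges uniformly in the spins, with the stated bound. The other properties are evident from the construction.
\end{proof}

Let $\ell_j=\ell_0L^j$, with $\ell_0$ large. We represent the model \eqref{H}, or a model \eqref{Jtau}, in two ways.

\emph{The direct representation} is used for plus boundary conditions and on tori. The difference between $-\beta H$ and the reference exponent is a sum of local terms. We assign them to squares $Q(x,\ell_0)$ in a translation covariant way. This gives a potential $W_0$ in a single background.

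\emph{The dual representation} is used for free boundary conditions and on tori. Write the perturbation as a sum of local polynomials in the bond variables of $\Lambda$, translation covariantly away from $K$. This is possible by our rule for free boundary conditions. Let $t_e=\tanh\beta_0J_e$ and $\mathcal X=\{x_1,\dots,x_k\}$, with $k$ even (for odd $k$ both correlations in \eqref{mainbound} vanish). For a multilinear polynomial $F(\eta)$,
\[
\sum_\sigma\sigma_{\mathcal X}F(\eta)\prod_e(1+t_e\eta_e)=2^{\#\Lambda}\sum_{n:\ \partial n=\mathcal X}F^\dagger(\eta^*)\prod_et_e^{n_e}.
\]
Here $n_e\in\{0,1\}$, $\eta_e^*=1-2n_e$, and $F^\dagger$ is obtained by substituting $t_e^{\eta_e^*}$ for $\eta_e$. The map $F\mapsto F^\dagger$ is multiplicative on disjoint supports, and increases the norm of a function on $Y$ by at most $C^{\#Y}$. Repeat the proof of Lemma \ref{T}, with $X^+=X$ and with this map in place of $P_Y$. For couplings close enough to the reference ones, depending on $\ell_0$, this turns the perturbation into $e^{W_0}$. The potential $W_0$ is a function of $\eta^*$, real and analytic in the couplings.

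Join the $x_i$ in pairs by paths at distance at least $d$ from $K$, and put $s_e=-1$ on the edges used an odd number of times. Then the $\eta^*_e$ are the bond variables of spins on the faces. By self-duality their couplings are again $\beta_0J_l$, and the $x_i$ become frustrated plaquettes. Each component of $K$ gives a frozen face. Summing over the signs of these faces, which we absorb into $s$, or over the homology classes of $n$ on the torus, we get a finite positive combination of backgrounds.

In both representations, admissibility implies that the backgrounds are \emph{$d$-good}. This means that every square of radius $d/20$ embeds in $\bS$ and is of one of two kinds:
\begin{itemize}
\item it is gauge equivalent to a square with $s\equiv1$, and contains no whole component of the frozen set;
\item it has no frozen site, and exactly one frustrated plaquette.
\end{itemize}
Two backgrounds in the same sum are gauge equivalent on each such square.

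A polymer is \emph{regular} if its bounding rectangle embeds in $\bS$ and contains no frozen site and no frustrated plaquette. On regular polymers, $W_0$ coincides up to gauge with an even, translation invariant potential $W_0^\infty$ on the plane.

\section{The renormalized expansion}\label{s3}

\subsection{Localization and renormalization}

Let $S=(\log L)^2$. A polymer at scale $\ell=\ell_j$ is \emph{small} if $|X|\le S$. Its diameter is then at most $r=CS\ell$. Let $x(X)$ be its first point in the lexicographic order. For a plane potential, the \emph{running coupling constants} are
\[
\upsilon(W)=\Big(\ell\sum_{x(X)=0}\sm(W_X),\ \sum_{x(X)=0}\st(W_X)\Big)\in\R\times\R^2 .
\]
Translation invariance gives $\sum_{x(X)=0}e^{|X|}\|W_X\|\le C\ell^{-2}\|W\|$, so $|\upsilon(W)|\le C\|W\|$. Let $F$ be the sum of the small terms of $W^\infty_j$ with $x(X)=0$. Put $E=(P_\ell\epsilon-\mu(\epsilon))/\sm(\epsilon)$, so that $\sm(E)=1$ and $\|E\|\le C/\ell$. In a background, let $E_x=E(x)$ if $Q(x,\ell)$ is regular, and $E_x=0$ otherwise.

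The step from $W_j$ to $W_{j+1}$ has four parts.
\begin{enumerate}
\item Move each small term $W_X$ to the polymer $Q(x(X),r)$.
\item For each $x$, add $-\ell^{-1}\sum_l\sg_l(F)(E_{x+\ell e_l}-E_x)$ to the term of $Q(x,r)$. These additions sum to zero.
\item Apply $T$.
\item From each small term of the result, subtract its average over independent uniform free spins.
\end{enumerate}
The step preserves $\mu_\fB(e^W)$ up to the subtracted constants. The same rules define the plane flow $W^\infty_j$. Fix an even $N_0$ much larger than $S$. In a $d$-good background we run the flow as long as $N_0\ell_j\le d$.

By locality, $W_j$ agrees with $W_j^\infty$ on regular polymers. We call the remaining terms the \emph{edge part} $W^{\rm E}_j$. The pair $(W^\infty_{j+1},W^{\rm E}_{j+1})$ is an analytic function of $(W_j^\infty,W^{\rm E}_j)$ on a ball, with bounds independent of $j$ and $\fB$. Only small polymers produce constants. The constants are therefore the same for all backgrounds in one of the sums of Section \ref{s22}, and for all twists of a torus.

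\subsection{Bounds on the effective potential}

Let $\cL$ be the linearization of the step at $0$. Put $\theta=1/16$ and $\mathsf L=\mathrm{diag}(L,1,1)$.

\begin{lemma}\label{lin}
If $L$, and then $\ell_0$, are large enough,
\begin{gather}
\upsilon(\cL W^\infty)=\mathsf L\,\upsilon(W^\infty),\qquad
\|\cL W^\infty\|\le\theta\|W^\infty\|+C_L|\upsilon(W^\infty)|,\label{lin1}\\
\|(\cL W)^{\rm E}\|\le\theta\|W^{\rm E}\|+C_L\|W^\infty\|.\label{lin2}
\end{gather}
\end{lemma}

\begin{proof}
The functionals $\sm,\st$ are unchanged by translations and by $P_Y$, and vanish on constants. This gives the identity in \eqref{lin1}. By \eqref{shrink}, terms that are not small contribute at most $CL^2e^{-S/2}$ times their norm to each output. A small term gives an output polymer of bounded size, on which part 4 reduces the norm to at most the oscillation.

In the plane, parts 1 and 2 replace $F$ by a function $F'$ on $Q_r$ with
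\[
\sg(F')=0,\qquad \|F'\|\le CS^2\ell^{-2}\|W^\infty\|,\qquad |\ell\,\sm(F')|+|\st(F')|\le C|\upsilon|+Ce^{-S/2}\|W^\infty\|.
\]
At most $C(L\ell)^2$ translates of $F'$ enter the new norm. By Proposition \ref{bulk}(a) they contribute at most $CL|\upsilon|+C(S^5/L+Le^{-S/2})\|W^\infty\|$. This proves \eqref{lin1}.

In \eqref{lin2}, regular terms and the additions of part 2 contribute $C_L\|W^\infty\|$. A small non-regular term lies within distance $r$ of a frustrated plaquette or of a frozen site. Those near a given frustrated plaquette have total norm at most $CS^2\|W^{\rm E}\|$, and Lemma \ref{mix}(b) gains a factor $C(S/L)^c$.

Assign each of the others to a square $b=Q(x,2r)$, $x\in r\Z^2$, that contains it and meets $K$. The terms assigned to one $b$ have total norm at most $CS^2\|W^{\rm E}\|$. Let $R=\lfloor L\ell/2\rfloor$. The squares $b$ entering the new norm near a given point lie in a bounded number of squares $Q(z,c_0R)$, and the corresponding output polymers contain $Q(z,R)$. By Proposition \ref{edge} they contribute at most $CS^2(S/L)^{1/4}\|W^{\rm E}\|$, once $\ell_0$ is large. All these coefficients tend to $0$ as $L\to\infty$.
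\end{proof}

From now on $L,\ell_0,N_0$ are fixed and constants may depend on them. Consider two flows of norm at most $\zeta$, and let $\delta_j$ be the difference of their plane parts. By Cauchy's estimate the differences obey \eqref{lin1} and \eqref{lin2}, up to errors $C\zeta\|\delta_j\|$ in the plane and $C\zeta(\|\delta_j\|+\|\delta^{\rm E}_j\|)$ on the edge. Iterating \eqref{lin2} gives the following.

\begin{lemma}\label{edgeflow}
Let $\nu\in\{1,\frac12\}$, and let $\zeta$ be small. Suppose that two plane flows have norm at most $\zeta$, and that $\|\delta_i\|\le A\nu^i$, for all $i\le j$. Suppose that the initial potentials in a $d$-good background obey the same bounds, and that $N_0\ell_j\le d$. Then in this background the potentials at scale $j$ have norm at most $C\zeta$ and differ by at most $CA\nu^j$.
\end{lemma}

\subsection{The flow of the running coupling constants}

Write $\Theta_n$ for $\Theta_N$ with $N=N_0\ell_n$. The partition functions $Z^\alpha$ are linear combinations of the weights of four backgrounds, in either representation, and the subtracted constants cancel in $\Theta_n$. At scale $n$ the tori are covered by a bounded number of squares of radius $\ell_n$. By Proposition \ref{torus}(a), $\Theta_n$ is thus an analytic function of the potentials $W_n$, with uniform bounds near $0$.

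A variation $\xi$ of the couplings at $J^{\tau_0}$ gives a solution $\xi_j$ of the linearized flow, with $\upsilon(\xi_j)=\mathsf L^j\upsilon(\xi_0)$. By Lemma \ref{lin}, $\partial_\xi\Theta_n\to0$ if $\upsilon(\xi_0)=0$. Likewise $\partial_\xi\Theta_n$ is bounded if the first component of $\upsilon(\xi_0)$ vanishes.

Compare this with Proposition \ref{torus}(b,c), taking the diagonal $e_1+e_2$. It follows that $\xi\mapsto\upsilon(\xi_0)$ is a bijection of $\R^3$, and that it maps the tangent plane of the critical surface onto $\{0\}\times\R^2$. Let $\xi^0,\xi^1,\xi^2$ be the preimages of the standard basis. Then the matrices
\[
M_n=\big(L^{-n}\partial_{\xi^0}\Theta_n,\ \partial_{\xi^1}\Theta_n,\ \partial_{\xi^2}\Theta_n\big)
\]
converge to an invertible matrix.

For any variation $\xi$, including one along the other diagonal, $\partial_\xi\Theta_n=M_n\mathsf L^n\upsilon(\xi_0)+o(1)$. The two one-sided derivatives of $J^\tau$ in $\Re\tau$ give the same limit of $\partial_\xi\Theta_n$, so they have the same $\upsilon$.

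\begin{lemma}\label{match}
Let $\nu\in\{1,\frac12\}$, and let $B,B'$ be small. Consider two Hamiltonians, in either representation. Suppose that the second has a flow of norm at most $B'$ at all scales. Suppose that their initial potentials differ by at most $B$, and that their values of $\Theta_n$ differ by at most $B\nu^n$ for all $n$. Then $\|\delta_j\|\le CB\nu^j$ for all $j$.
\end{lemma}

\begin{proof}
Suppose $\|\delta_i\|\le A\nu^i$ for $i\le j$, where $A\ge B$ and $\zeta=A+B'$ is small. Fix a large integer $p$ and put $n=j+p$. For $\zeta$ small depending on $p$, both flows are defined up to scale $n$.

On the plane and on the tori of size $N_0\ell_n$, subtract from the difference at scale $j$ the combination of $L^{-j}\xi^0_j,\xi^1_j,\xi^2_j$ with coefficients $\upsilon(\delta_j)$. The rest has $\upsilon=0$. By Lemma \ref{edgeflow} its norm, edge part included, is at most $CA\nu^j$. By Lemma \ref{lin}, $p$ linearized steps reduce it to $Cp\theta^pA\nu^j$. Hence the difference of the values of $\Theta_n$ equals
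\[
M_n\mathsf L^p\upsilon(\delta_j)+O\big((p\theta^p+C_p\zeta)A\nu^j\big).
\]
It follows that $|\upsilon(\delta_j)|\le CB\nu^j+C(p\theta^p+C_p\zeta)A\nu^j$. Choose $p$ large, $A$ a large multiple of $B$, and then $B,B'$ small. Now \eqref{lin1} gives $\|\delta_{j+1}\|\le A\nu^{j+1}$.
\end{proof}

\begin{proposition}\label{tune}
For small $\lambda$ there are $\beta_c=\beta_0+O(\lambda)$ and $\tau=\tau_0+O(\lambda)$ with the following property. In both representations, the flow $W_j$ of $\beta_cH$ and the flow $W_j^*$ of $J^\tau$ have norm $O(\lambda)$, and
\begin{equation}\label{close}
\|W_j-W_j^*\|\le C|\lambda|2^{-j}.
\end{equation}
This holds in the plane for all $j$, and in each of our $d$-good backgrounds for $N_0\ell_j\le d$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{match} with $\nu=1$ to $J^\tau$ and $J^{\tau_0}$, using Proposition \ref{torus}(b). This gives $\|W_j^*\|\le C|\tau-\tau_0|$ for all $j$.

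We first work in the direct representation, with $\lambda\neq0$. Let $w=(\beta,\tau)$ range over the ball $|w-w_0|\le M|\lambda|$, where $w_0=(\beta_0,\tau_0)$. Put $\upsilon_j=\upsilon(\delta_j)$ and $r_j=4^{-j}|\lambda|$. By the discussion before Lemma \ref{match},
\[
\upsilon_0=\mathsf B(w-w_0)+o(|w-w_0|)+O(\lambda),
\]
with $\mathsf B$ invertible. Fix $M$ so that, on the boundary sphere, $|\upsilon_0|\ge2r_0$ and $\upsilon_0$ has non-zero degree.

As long as $|\upsilon_i|\le2r_i$ for $i<j$, \eqref{lin1} gives $\|\delta_j\|\le Cr_j$. If in addition $r_j\le|\upsilon_j|\le2r_j$, then $\upsilon_{j+1}=\mathsf L\upsilon_j+O(|\lambda|r_j)$. So $|\upsilon_{j+1}|\ge2r_{j+1}$ and $\upsilon_{j+1}\cdot\upsilon_j>0$.

Let $\chi(t)=\min\{1,(t-1)_+\}$. Suppose that for some $n$ no $w$ satisfies $|\upsilon_j|\le r_j$ for all $j\le n$. Then
\[
w\mapsto\sum_{j\le n+1}\chi(|\upsilon_j|/r_j)\prod_{i<j}\big(1-\chi(|\upsilon_i|/r_i)\big)\,\upsilon_j
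\]
is continuous and nowhere zero on the ball, and equals $\upsilon_0$ on the sphere. This contradicts the degree. By compactness, some $w$ has $|\upsilon_j|\le r_j$ for all $j$. For this $w$, Lemma \ref{edgeflow} gives \eqref{close}.

In particular the values of $\Theta_n$ for the two models differ by $O(\lambda2^{-n})$. This statement does not depend on the representation. Lemma \ref{match} with $\nu=\frac12$, and Lemma \ref{edgeflow}, now give \eqref{close} in the dual representation.
\end{proof}

\section{Correlation functions}\label{s4}

\subsection{The effective vertex renormalizations}

Add sources $\sum_iA_i\cO_i(y_i)$ to the exponent, with $A_i^2=0$. In the direct representation the spins $\sigma_{x_i}$ are treated as sources too. The potential becomes $W_j+\sum_IA_I\cO^I_j$, where $A_I=\prod_{i\in I}A_i$, and each polymer of $\cO_j^I$ contains the points indexed by $I$. For the source terms we change the step as follows. Small terms of $\cO^{\{i\}}_j$ are moved to the square of radius $r$ about the $i$-th point. Part 2 is omitted, and $T$ is expanded in powers of $A$.

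The regular part of $\cO^{\{i\}}_j$ is a translate of a plane flow $\cO_{j+1}=\cM_j(W_j^\infty)\cO_j$. The linear map $\cM_j$ is analytic in $W^\infty_j$. All other source terms have diameter at least $cd$; call them $\mathcal R^I_j$. The extra weight in Lemma \ref{T} gives
\begin{equation}\label{rem}
\|\mathcal R^I_{j+1}\|\le Ce^{-cd/\ell_{j+1}}\sum_{\pi}\prod_{I'\in\pi}\|\cO^{I'}_j\|,
\end{equation}
where $\pi$ runs over the partitions of $I$. The corresponding Lipschitz bound holds for differences.

In the even case put $\Delta=1$ and $z_j(\cO_j)=\ell_j^{-1}\sum_X\sm(\cO_{j,X})$. In the odd case put $\Delta=1/8$ and $z_j(\cO_j)=\ell_j^{-1/8}\sum_X\sz(\cO_{j,X})$. As in Lemma \ref{lin}, Proposition \ref{bulk} gives, for $L$ large,
\begin{equation}\label{obs}
z_{j+1}(\cM_j(0)\cO)=L^{-\Delta}z_j(\cO),\qquad
\|\cM_j(0)\cO\|\le L^{-\Delta}\big(\theta\|\cO\|+C|z_j(\cO)|\big).
\end{equation}
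Let $\mathcal E_j$ be the plane flow along $W^*$ of $\epsilon$ in the even case, and of $\sigma_0$ in the odd case. Let $\cO_j$ be the plane flow along $W$ of a local function $\cO$ of the same parity.

\begin{lemma}\label{vertex}
We have $\|\mathcal E_j\|\le C\ell_j^{-\Delta}$. There is a number $Z(\cO)$ such that $\|\cO_j-Z(\cO)\mathcal E_j\|\le C2^{-j}\ell_j^{-\Delta}$. For $\cO=\epsilon$ and $\cO=\sigma_0$ it equals $1+O(\lambda)$.
\end{lemma}

\begin{proof}
Put $\varpi_j=|z_j(\mathcal E_j)|$, so that $\varpi_0\ge c$. By \eqref{obs}, for $A$ large and $\lambda$ small the cone $\|\mathcal E_j\|\le A\varpi_j$ is invariant, and $\varpi_{j+1}=L^{-\Delta}\varpi_j(1+O(\lambda))$.

Write $\cO_j=Z_j\mathcal E_j+\mathcal Y_j$ with $z_j(\mathcal Y_j)=0$, and put $d_j=\|\mathcal Y_j\|/\varpi_j$. By \eqref{obs} and \eqref{close},
\[
d_{j+1}\le2\theta d_j+C|\lambda||Z_j|2^{-j},\qquad|Z_{j+1}-Z_j|\le C|\lambda|\big(d_j+|Z_j|2^{-j}\big).
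\]
Hence $Z_j$ converges, and $\|\cO_j-Z(\cO)\mathcal E_j\|\le C2^{-j}\varpi_j$. For $\cO=\epsilon$ or $\sigma_0$ we have $Z_0=1+O(\lambda)$ and $d_0=O(\lambda)$.

It remains to show that $\varpi_j\le C\ell_j^{-\Delta}$. In the even case, let $\cD_n$ be the derivative of $\Theta^0_n$ with respect to the coupling of a single horizontal bond. In the odd case, let $\cD_n$ be the magnetization at the center of a plus square of radius $N_0\ell_n$. By Proposition \ref{torus}(c) and by (F2), $|\cD_n|\asymp\ell_n^{-\Delta}$ for large $n$, both for $J^\tau$ and for $J^{\tau_0}$. Moreover $\cD_n$ is a bounded linear functional of the source term at scale $n$, depending analytically on the potential.

Take $n=j+p$. At scale $j$, subtract from the source flow of $J^\tau$ the multiple $\gamma_j$ of the source flow of $J^{\tau_0}$ that has the same $z_j$. Then $|\gamma_j|\asymp\varpi_j\ell_j^\Delta$. Running $p$ more steps, and using \eqref{rem} and \eqref{obs}, we get
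\[
\cD_n(J^\tau)=\gamma_j\cD_n(J^{\tau_0})+O\big((\theta^pL^{-\Delta p}+C_p|\lambda|)\varpi_j\big).
\]
The first term on the right is at least $cL^{-\Delta p}\varpi_j$ in modulus, with $c$ independent of $p$. It dominates for $p$ large and $\lambda$ small, which gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Stop the flow at the last $n$ with $N_0\ell_n\le d$, and put $\kappa=\log2/\log L$. Let $\mathcal E_j^I$ be the source terms of the comparison model. Put $\Delta_I=\sum_{i\in I}\Delta_i$, and let $Z_I$ be the product of the corresponding constants of Lemma \ref{vertex}. We use that lemma and \eqref{rem}, by induction on $|I|$ and $j$. The factor $Ce^{-cd/\ell_{j+1}}$ is as small as we like, except at a bounded number of final steps. This gives
\begin{equation}\label{final}
\|\mathcal E^I_n\|\le Cd^{-\Delta_I},\qquad\|\cO^I_n-Z_I\mathcal E_n^I\|\le Cd^{-\Delta_I-\kappa}.
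\end{equation}

Only single even sources produce constants. They are the constants $c_j(\cO)$ of the plane flow, and $|c_j(\cO)|\le C\ell_j^{-1}$. Define $e(\cO)=\sum_jc_j(\cO)$, and $e^*_\tau$ similarly. Running the flow on large tori shows that these are the infinite volume expectations. By Lemma \ref{vertex}, the tail $\sum_{j>n}c_j(\cO)$ equals $Z(\cO)$ times the tail for the comparison model, up to $Cd^{-1-\kappa}$.

\emph{Direct representation.} The first correlation in \eqref{mainbound} is the coefficient of the product of all the $A_i$ in
\[
\exp\Big(-\sum_iA_i\sum_{j>n}c_j(\cO_i)\Big)\,\frac{\mu_\fB\big(e^{W_n+\sum_IA_I\cO_n^I}\big)}{\mu_\fB(e^{W_n})}.
\]
The same formula holds for the comparison model. The domain is covered by a number of squares of radius $\ell_n$ that depends only on $D$. So $\sum_XW_{n,X}$ is real and bounded, and the denominator is bounded away from zero. Now \eqref{close} and \eqref{final} give \eqref{mainbound}, with $Z_\sigma=Z(\sigma_0)$.

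\emph{Dual representation.} The numerator and the denominator are now positive combinations over backgrounds, with and without the $k$ frustrated plaquettes. By locality, the constants subtracted in the two cases differ by $k\chi_n$, where $\chi_n$ does not depend on the domain. Let $\chi_n^*$ be the same quantity for $W^*$. By \eqref{close}, the increments of $\chi_j-\chi_j^*$ are $O(\lambda2^{-j})$. So $e^{\chi_n-\chi_n^*}=Z_\sigma'+O(d^{-\kappa})$, with $Z'_\sigma=1+O(\lambda)$.

Apply \eqref{close} and \eqref{final} in each background. Since $e^{W_n^*}$ is bounded above and below, the total error is at most $Cd^{-m-\kappa}\av{\sigma_{\mathcal X}}^*_{\tau;\Lambda}$. By GKS and (F2), the last factor is at most $Cd^{-k/8}$. This gives \eqref{mainbound} with $Z_\sigma'$.

\emph{The constants agree.} Both representations apply on a torus. There the spin two-point function is at least $cd^{-1/4}$, by (F1) and (F2), so $Z_\sigma'=Z_\sigma$. In both representations, $Z(\cO)$ is the limit of the ratio between the derivative of $\Theta_n^0$ with respect to the source of $\cO$ and $\cD_n(J^\tau)$.

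\emph{Large tori.} In the direct representation, continue the flow beyond $n$, up to the size of the torus. After a bounded number of steps all marked points lie in one square of radius $\ell_j$. From then on, move all small source terms to the square of radius $r$ about its center, and subtract their constants. By Lemma \ref{mix}(b) the linear part contracts by $\theta$. By induction on $|I|$, the norms in \eqref{final} then decay geometrically in $j-n$. The constants are therefore summable, with the bounds \eqref{final}, and \eqref{mainbound} follows uniformly in the size of the torus.

\emph{Symmetries.} Suppose that $H$ is invariant under a lattice reflection, which maps $J^\tau$ to $J^{\tau'}$. Then $\tau'=-\bar\tau$ for a reflection in an axis, and $\tau'=1/\bar\tau$ for the reflection in the diagonal. The bound \eqref{close} also holds on the reflected tori. So $\Theta_n(\beta_cH)$ converges both to $(0,f(\tau))$ and to $(0,f(\tau'))$. Hence $\tau'=\tau$. \qed

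\subsection{Proof of Corollary \ref{cor}}

By Theorem \ref{main} it suffices to treat the model $J^\tau$. In case 3 it is the isotropic square lattice model, and the statement is the main theorem of \cite{CHI21}. In case 1 with $m=0$ it is (F2).

For $m>0$, let $F_r=\sigma_0\sigma_{re_1}$, and work on the lattice of $J^\tau$, with infinite volume measure $\mu^*$. By (F1) and (F2), $\|P_{2r}F_r\|\le Cr^{-1/4}$. Put $\gamma_r=r^{-3/4}\sm(F_r)/\sm(\epsilon)$, which is bounded. Proposition \ref{bulk}(a) gives
\[
\big\|r^{-3/4}P_R(F_r-\mu^*(F_r))-\gamma_rP_R(\epsilon-e^*_\tau)\big\|\le Cr/R^2,\qquad\|P_R(\epsilon-e^*_\tau)\|\le C/R.
\]
Take $R\asymp1/a$ and $r=\lfloor\varrho/a\rfloor$, and apply $P_R$ around each marked point. Up to $O(\varrho)$, the rescaled mixed correlation, multiplied by $\gamma_r^m$, equals a rescaled spin correlation with one factor $r^{-3/4}(F_r-\mu^*(F_r))$ at each $y_i$. By (F2) the latter converges as $a\to0$.

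As $\varrho\to0$, this limit tends to a constant times the continuum mixed correlation, by the fusion rule $\sigma(y)\sigma(y+\varrho)=\varrho^{-1/4}(1+\frac12\varrho\,\varepsilon(y)+o(\varrho))$ of \cite{CHI21}. For $k=0$, $m=1$ and a smooth domain, $a^{-1}\av{\epsilon-e^*_\tau}$ has a non-zero limit by \cite[Section 2.2]{Mah}. Hence $\gamma_r$ has a non-zero limit as $r\to\infty$, and case 1 follows.

In case 2, duality maps the bond energies to affine functions of the bond energies of the dual isoradial model, with plus boundary conditions. The argument just given applies to that model. The explicit constant in \cite{Mah} shows that the normalization changes only by a sign, and $\av{\varepsilon\cdots\varepsilon}^{\rm free}=(-1)^m\av{\varepsilon\cdots\varepsilon}^+$. \qed

\appendix

\section{Proof of the bulk estimates}

\subsection{Proof of Lemma \ref{mix}}

(a) The logarithm of the joint law of the spins on $\partial Q_r$ and $\partial Q_{2r}$ is supermodular. It therefore suffices to bound its mixed difference between constant configurations. Merge the free sites of each contour into one vertex. The mixed difference is then $4J$, where $J$ is the effective coupling of the two vertices in the presence of the fields created by $K$.

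Apply (F3) with $o$ the inner vertex and $h=\infty$ at the outer one. Choose $g(o)$ to cancel the effective field at $o$. This bounds $\tanh J$ by the correlation of the two vertices at zero field, which is at most $1-c$ by GKS and (F1).

(b) For any signs and any boundary spins, the FK measure is the wired measure conditioned on a decreasing event. Couple the measures for two boundary conditions below a common wired configuration, by exploring the boundary cluster of the latter. If this cluster misses $Q_r$, the unexplored part has the same law in both. Now use (F1). \qed

\subsection{Odd functions}

The coupling below goes back to \cite{Kes}; see \cite{CF} for the FK model. Let $F$ be odd and supported in $Q_r$, with $\|F\|\le1$. For a circuit $\Gamma$ surrounding $Q_r$, let $\av{\cdot}^+_\Gamma$ and $\phi^1_\Gamma$ be the plus and wired measures inside it. Put
\[
y_\Gamma=\av F^+_\Gamma\big/\phi^1_\Gamma(Q_r\leftrightarrow\Gamma).
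\]
Since $F$ is odd, $y_\Gamma$ is the expectation of $F$ given $Q_r\leftrightarrow\Gamma$.

Let $\Gamma,\Gamma'$ surround $Q_\rho$. By FKG, the two conditioned measures can be coupled edge by edge above a common free configuration in $Q_\rho$. Explore from the outside until the outermost open circuit $\Gamma''$ of that configuration around $Q_r$ is found. Given the explored edges, both conditional expectations equal $y_{\Gamma''}$. So $|y_\Gamma-y_{\Gamma'}|\le C(r/\rho)^c$, and $y_\Gamma$ has a limit $y(F)$.

Define $\sz(F)=\lim_{\rho\to\infty}\av F^+_{Q_\rho}/\av{\sigma_0}^+_{Q_\rho}=y(F)/y(\sigma_0)$. This is unchanged by each $P_Y$. By (F2), $y(\sigma_0)\asymp r^{-1/8}$.

Work in $Q_{2R}$ with plus boundary conditions. Let $G$ be a function of the spins on $\partial Q_R$ with $\|G\|\le1$. Only FK configurations in $\mathcal A=\{Q_r\leftrightarrow\partial Q_R\}$ contribute to $\av{FG}$. Put $\rho=\sqrt{rR}$. Given $\mathcal A$, there is an open circuit in $Q_R\setminus Q_\rho$ with probability at least $1-C(\rho/R)^c$. Conditioning on the outermost one, we get
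\[
|\av{FG}|\le\phi(\mathcal A)\big(|y(F)|+C(r/R)^{c/2}\big).
\]
Take $G=\operatorname{sgn}P_RF$. By Lemma \ref{mix}(a), $\|P_{2R}F\|\le C\av{|P_RF|}$. Since $\phi(\mathcal A)\le C(r/R)^{1/8}$, this proves Proposition \ref{bulk}(b). \qed

\subsection{Even functions}

\paragraph{Step 1: reduction to ferromagnets.}
Let $F$ be even and supported in $Q_r$. Let $r'=C_1r$, with $C_1$ large. We claim that
\begin{equation}\label{mixture}
\mu(FG)=\sum_iw_i\av G_i,\qquad\sum_i|w_i|\le C\|F\|,
\end{equation}
for all $G$ supported outside the interior of $Q_{r'}$. Here each $\av\cdot_i$ is obtained by changing the couplings in $Q_{r'}$ to values in $\{0,\infty\}$.

Condition on the FK edges in $Q_{r'}$; this gives such a measure. Let $N$ be the number of clusters joining $Q_r$ to $\partial Q_{r'}$. Exploring them one at a time and using (F1), we get $\phi(N\ge n)\le(CC_1^{-c})^n$. Averaging over the spins of the clusters that miss $\partial Q_{r'}$ turns $F$ into an even function of the spins of these $N$ clusters, bounded by $\|F\|$.

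Contract all clusters, and take a minimal tree of edges of $Q_r$ that connects the $N$ marked ones. It splits into at most $2N$ paths, whose interior vertices are unmarked and of degree two. Expand our function in products of the indicators that the two ends of a path have equal spins. The coefficients have absolute sum at most $9^N\|F\|$. As far as $G$ is concerned, inserting such a product amounts to setting $J=\infty$ on the chosen paths and multiplying by a probability. Since $9^N$ has bounded expectation, \eqref{mixture} follows.

The same argument applies to an even function on $\partial Q_R$, in the square $Q_{2R}$ with free boundary conditions. The couplings are then changed outside $Q_{R/C_1}$.

\paragraph{Step 2: fermions.}
For a finite planar graph put $\sin\theta_e=\tanh2J_e$. A \emph{corner} is a pair formed by a vertex and an incident face, oriented counterclockwise around the vertex. Each edge has two incoming and two outgoing corners. Let $U$ be the matrix on corners that, at each edge, maps the incoming values to the outgoing ones by an orthogonal $2\times2$ block. The entries are $\pm\cos\theta_e$ between corners at the same vertex, and $\pm\sin\theta_e$ between corners in the same face. The signs have product $-1$ around each vertex and each face; for the outer face this follows from Euler's formula.

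Then $I-U$ is a Kasteleyn matrix of the bipartite graph of \cite{Dub}. We use three known facts \cite{Dub,BdT,CD,CCK}.
\begin{itemize}
\item $\det(I-U)=2^{-n}Z^2/\prod_e\cosh2J_e$, where $Z$ is the partition function and $n$ the number of vertices.
\item For distinct corners $z,w$ at vertices $v,v'$, the matrix $\mathsf G=(I-U)^{-1}$ has entries $\mathsf G(z,w)=\pm\frac12\av{\sigma_v\sigma_{v'}\prod_{e\in\gamma}e^{-2J_e\eta_e}}$. Here $\gamma$ is any dual path between their faces, and the sign does not depend on the couplings.
\item On a critical periodic isoradial graph the signs can be chosen periodic, with $|\det(I-\hat U(k))|\asymp|k|^2$ on the Brillouin zone.
\end{itemize}
Since $U$ is orthogonal, $\mathsf G-\frac12I$ is antisymmetric. Let $\mathsf A=I-U$ on the infinite critical graph. A \emph{solution} is a function $f$ with $\mathsf Af=0$.

The kernel of $I-\hat U(0)$ has dimension at most two. If its dimension were one, the corresponding eigenphase would be smooth and odd in $k$, and would vanish at points $k\ne0$. So the space $\cP_0$ of periodic solutions has dimension two. On it, $I-\hat U(k)$ reduces at first order to $i(k_1D_1+k_2D_2)$, which is invertible for $k\ne0$. Hence the space $\cP_1$ of solutions that are affine in the lattice position has dimension four. Moreover the derivative in any direction maps $\cP_1/\cP_0$ bijectively onto $\cP_0$.

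By Fourier transform, $\mathsf A$ has an inverse $\mathsf G_0$, whose $n$-th differences decay like $|z-w|^{-1-n}$. If $f$ is a solution in $Q_\rho$ and $\chi$ is the indicator of a slightly smaller square, then $\chi f=\mathsf G_0\mathsf A\chi f$, and $\mathsf A\chi f$ is supported near its boundary. So the $n$-th differences of $f$ are at most $C\rho^{-n}\sup|f|$ in $Q_{\rho/2}$.

Project the discrete Taylor polynomial of $f$ at the origin onto $\cP_1$. This gives $\Pi f\in\cP_1$, linear in $f$, of slope at most $C\rho^{-1}\sup|f|$, with
\begin{equation}\label{taylor}
|f-\Pi f|(z)\le C(1+|z|)^2\rho^{-2}\sup|f|.
\end{equation}

\paragraph{Step 3: an a priori bound.}
Consider a finite square with arbitrary couplings in $[0,\infty]$, critical in $Q(z,\rho)\cup Q(w,\rho)$. We claim that
\begin{equation}\label{apriori}
|\mathsf G(z,w)-\mathsf G_0(z,w)|\le C/\rho .
\end{equation}
By continuity we may assume that all couplings lie in $(0,\infty)$.

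If $Uf=f$, define $\mathcal H$ on vertices and faces by $\mathcal H(\text{vertex})-\mathcal H(\text{face})=f(\text{corner})^2$. This is consistent because the blocks are orthogonal. Suppose that $\mathcal H(v)\ge\mathcal H(v')$ for all neighbors $v'$ of $v$. Consecutive corners at $v$ satisfy $f(c_{i+1})=\pm\cos\theta\,f(c_i)\pm\sin\theta\,f(c')$, and the assumption says that $|f(c')|\le|f(c_{i+1})|$. So if $f(c_{i+1})\ne0$, the term $\pm f(c_i)$ has the same sign as $f(c_{i+1})$. Going around $v$ contradicts the sign rule. Thus $f$ vanishes around $v$, and $\mathcal H(v')=\mathcal H(v)$ for all neighbors. This is a strong maximum principle on vertices. In the same way there is a strong minimum principle on faces.

Next, a solution in $Q(z,\rho)$ satisfies
\begin{equation}\label{reg}
f(z)^2\le C\rho^{-1}\osc_{Q(z,\rho)}\mathcal H .
\end{equation}
Indeed, choose $z'$ maximizing $\rho'f(z')^2$, where $\rho'=\rho-|z'-z|$. If $\rho'$ is bounded, \eqref{reg} is trivial. Otherwise $|f|\le2|f(z')|$ on $Q(z',\rho'/2)$. So on $Q(z',\delta\rho')$, $f$ is within $C\delta|f(z')|$ of some $p\in\cP_0$. The function $\mathcal H$ of $p$ has mean gradient at least $c|p|^2$: if it were periodic, the maximum principle would force $p=0$. For a fixed small $\delta$ we get $\osc\mathcal H\ge c\rho'f(z')^2$, which proves \eqref{reg}.

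Now take $f=\mathsf G(\cdot,w)$. Then $f(w)=\frac12$ and $(Uf)(w)=-\frac12$. So $\mathcal H$ is defined globally, and both principles hold away from $w$. Let $M$ be the maximum of $|f-\mathsf G_0(\cdot,w)|$ on $Q(w,\rho/4)$. The oscillation of $\mathcal H$ outside $Q(w,\delta\rho)$ is at most its oscillation near $\partial Q(w,\delta\rho)$. It is therefore at most $C\delta\rho\,((\delta\rho)^{-2}+M^2)$.

Use \eqref{reg} near $\partial Q(w,\rho/2)$, and then the formula $\chi g=\mathsf G_0\mathsf A\chi g$ for the solution $g=f-\mathsf G_0(\cdot,w)$. This gives $M^2\le C\delta^{-1}\rho^{-2}+C\delta M^2$. Hence $M\le C/\rho$, and the oscillation above is at most $C/\rho$. For $z\notin Q(w,\rho/4)$, one more application of \eqref{reg} completes the proof of \eqref{apriori}.

\paragraph{Step 4: the determinant.}
Take an inner and an outer state from Step 1. The inner one changes $\mathsf A$ into $\mathsf A+\Sigma$, with $\Sigma$ supported near $Q_{r'}$. The outer one has Green's function $\mathsf G_0+\mathsf S_{\rm out}$. By \eqref{apriori}, $|\mathsf S_{\rm out}|\le C/R$ on $Q_{cR}\times Q_{cR}$, where it is antisymmetric and a solution in each variable.

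Also by \eqref{apriori}, the Green's functions of large critical squares converge to $\mathsf G_0$. The ratio $\det(I+\Sigma\mathsf G_0)$ is positive, by finite energy. Put $\hat\Sigma=(I+\Sigma\mathsf G_0)^{-1}\Sigma$. The inner state has Green's function $\mathsf G_0+\mathsf S_{\rm in}$, with $\mathsf S_{\rm in}=-\mathsf G_0\hat\Sigma\mathsf G_0$. This kernel is antisymmetric, and $|\mathsf S_{\rm in}|\le C/r$ outside $Q_{2r'}$.

Let $\mathsf k$ be the expectation, in the outer state, of the density of the inner state with respect to $\mu$ on $\partial Q_{r'}$. Let $\chi$ be the indicator of $Q_{3r'}$. By Step 2,
\[
\mathsf k^2=\det(I+\hat\Sigma\mathsf S_{\rm out})=\det(I-\mathsf S_{\rm in}\mathsf A\chi\mathsf S_{\rm out}\chi\mathsf A).
\]
The last determinant involves only $O(r)$ corners near $\partial Q_{3r'}$, and the entries of $\mathsf S_{\rm in}\mathsf A\chi\mathsf S_{\rm out}\chi\mathsf A$ are $O(1/R)$.

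For solutions $f,g$, the identity $\mathsf G_0^T=I-\mathsf G_0$ gives
\begin{equation}\label{form}
\mathcal B(g,f):=(g,\hat\Sigma f)=(\mathsf A\chi g,\mathsf S_{\rm in}\mathsf A\chi f).
\end{equation}
So $\mathcal B$ is antisymmetric, and $|\mathcal B(g,f)|\le Cr\sup|f|\sup|g|$, the suprema being over $Q_{4r'}$.

Choose a basis $p_1,p_2$ of $\cP_0$, and complete it by $q_1,q_2$ to a basis of $\cP_1$. Applying \eqref{taylor} in both variables, we get on $Q_{4r'}$
\[
\mathsf S_{\rm out}=\mathsf T_0+\mathsf T_1+O(r^2/R^3),\qquad
\mathsf T_0=a_0\,p_1\wedge p_2,\qquad\mathsf T_1=\sum_{i,l}a_{il}\,p_i\wedge q_l,
\]
with $a_0=O(R^{-1})$ and $a_{il}=O(R^{-2})$. Expanding the logarithm of the determinant,
\[
\mathsf k=1+\tfrac12\Tr\hat\Sigma(\mathsf T_0+\mathsf T_1)+\tfrac18(\Tr\hat\Sigma\mathsf T_0)^2-\tfrac14\Tr(\hat\Sigma\mathsf T_0)^2+O(r^3/R^3).
\]
The two quadratic terms cancel. Indeed, the non-zero spectrum of $\hat\Sigma\mathsf T_0$ is that of a product of two antisymmetric $2\times2$ matrices, which is a multiple of the identity. Thus $\mathsf k-1$ is linear in $\mathcal B(p_1,p_2)$ and $\mathcal B(p_i,q_l)$, up to $O(r^3/R^3)$.

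\paragraph{Step 5: conclusion.}
Put $\mathcal B_F=\sum_iw_i\mathcal B_i$. By \eqref{form} and the second fact in Step 2, $\mathcal B_F(g,f)$ is the covariance of $F$ with a fixed function of the spins near any sufficiently large square contour. So $\mathcal B_F$ is linear in $F$, translation covariant, zero on constants, and unchanged by each $P_Y$.

Put $\sm(F)=\mathcal B_F(p_1,p_2)$. Translating $F$ by $x$ changes the vector $(\mathcal B_F(p_i,q_l))\in\R^4$ by $\sm(F)$ times an injective linear function of $x$. We choose the coordinates $(\sg,\st)$ on $\R^4$ accordingly.

Apply Step 1 to $F$ and to $G=\operatorname{sgn}(P_RF-\mu(F))$, and sum the expansion of $\mathsf k-1$ over the inner and outer states. This bounds the expectation of $|P_RF-\mu(F)|$ in $Q_{2R}$ by the right side of the inequality in Proposition \ref{bulk}(a). Lemma \ref{mix}(a) turns this into a bound on $\|P_{2R}F-\mu(F)\|$.

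Finally, if $\sm$ vanished on a bond variable, the covariance of two of its translates would be $O(|x|^{-4})$. It is known to be of order $|x|^{-2}$; see \cite[Section 2.1]{Mah} for the general case. \qed

\section{Proof of the edge estimate}

Let $\av\cdot$ be the measure in which the spins in $K$ and on $\partial Q_R$ are frozen to $+1$. The frozen set, together with the exterior of $Q_R$, is connected. For a set $U$, write $U^+$ for the event that all its spins are $+1$. Let $\mathcal T=\partial Q_{R/2}$. For a square $b$ as in Proposition \ref{edge}, put
\[
h=1_{b^+}/\av{1_{b^+}},\qquad I(b,U)=\log\av{h\mid U^+}\ge0 .
\]

\paragraph{Step 1: reduction to $I(b,\mathcal T)$.}
The joint law of $(\sigma_b,\sigma_{\mathcal T})$ satisfies the FKG lattice condition. Apply it to the pairs $(\sigma_b,+)$ and $(+,\sigma_{\mathcal T})$. It shows that this law is at least $e^{-I(b,\mathcal T)}$ times the product of the law of $\sigma_b$ given $\mathcal T^+$ and the law of $\sigma_{\mathcal T}$ given $b^+$. Hence $|\Cov(F,G)|\le CI(b,\mathcal T)$ for $F$ on $b$ and $G$ on $\mathcal T$, both bounded by $1$. Taking $G=\operatorname{sgn}(P_{R/2}F-\av F)$ and using Lemma \ref{mix}(a), we get
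\[
\osc P_RF\le CI(b,\mathcal T).
\]

\paragraph{Step 2: replacing $\mathcal T$ by bulk squares.}
Let $M$ be a large constant and $\rho=c_0R(r/R)^{1/4}$. For $c_0$ small we can choose $M$ disjoint annuli $Q_{8a}\setminus Q_a$, with $a\asymp R$, between $\partial Q_{2c_0R}$ and $\mathcal T$. On each contour $\gamma=\partial Q_{3a}$ mark $O(R/\rho)$ points, at spacing at most $\rho$. Call a marked point $y$ \emph{good} if $\dist(y,K)>8\rho$. Let $U$ be the union of the squares $Q(y,\rho)$ over the good points.

Freeze $U$, and regard edges between frozen sites as open. We claim that a dual path crosses a given annulus with probability at most $C(\rho/R)^c$, whatever the edges outside it.

We may assume that some square $b$ meets $K$, so that $K$ crosses $\gamma$. Join each bad point to $K$ by a path of length at most $C\rho$. Each arc of $\gamma$ between consecutive bad points, together with its two connecting paths, is a path $\pi$ with both ends in $K$. The sum of these paths modulo two is $\gamma$. The edges of $\pi$ that are not frozen lie within distance $C\rho$ of its two ends.

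Reveal the edges of $Q_{2a}\setminus Q_a$ and of $Q_{8a}\setminus Q_{4a}$. Let $N$ and $N'$ be the numbers of dual clusters crossing these two annuli. By (F1) and successive exploration, they have exponential tails. Fix one crossing cluster in each annulus, and a point in each of the two clusters. Each $\pi$ can be closed up through the frozen set. So all dual paths between the two points that avoid the frozen edges cross $\pi$ with the same parity. They cross $\gamma$ an odd number of times, so this parity is odd for some $\pi$, which is determined by the two points.

A dual connection between the two clusters must therefore pass within $C\rho$ of an end of this $\pi$. By (F1), this has conditional probability at most $C(\rho/R)^c$. Summing over the $NN'$ pairs proves the claim.

For $M$ large, then, one of the annuli contains an open circuit with probability at least $1-C(r/R)^3$. This circuit meets $K$, so its spins are $+1$. By Lemma \ref{mix}(a), the conditional expectation of $h$ given the spins on $\partial Q_{2c_0R}$ is bounded by $C$. The monotone coupling now gives
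\[
\av{h\mid\mathcal T^+}\le\av{h\mid(\mathcal T\cup U)^+}\le\av{h\mid U^+}+C(r/R)^3 .
\]
The quantity $I(b,U)$ is an integral, over positive fields on $b$ and $U$, of sums of spin covariances. By GHS these covariances decrease when more spins are frozen to $+1$. So $I(b,U)$ is subadditive in $U$, and
\begin{equation}\label{sub}
I(b,\mathcal T)\le\sum_{y\ \rm good}I(b,Q(y,\rho))+C(r/R)^3 .
\end{equation}

\paragraph{Step 3: from a bulk square to one spin.}
Let $y$ be good and $Q=Q(y,\rho)$. Reveal FK edges from the inside, until the innermost open circuit $\Gamma$ in $Q(y,2\rho)\setminus Q$ is found or is known not to exist. Let $\mathcal F$ be the revealed information.

Both $\sigma_y$ and $h$ are positive combinations of products of spins. Each revealed edge therefore moves their conditional expectations in the same direction. It follows that $\Cov(\sigma_y,h)\ge\av{\Cov(\sigma_y,h\mid\mathcal F)}$, and the conditional covariance is non-negative by GKS.

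By FKG, (F1) and (F2), with probability at least $c\rho^{-1/8}$ the circuit exists and is connected to $y$. On this event both signs of $\sigma_\Gamma=\sigma_y$ have conditional probability at least $c$, by (F1). Moreover $\av{h\mid\Gamma^+}\ge\av{h\mid Q^+}$, while the expectation of $h$ given $\sigma_\Gamma=-1$ is at most $1$. Hence
\[
\av{\sigma_y\mid b^+}-\av{\sigma_y}=\Cov(\sigma_y,h)\ge c\rho^{-1/8}\big(\av{h\mid Q^+}-1\big).
\]
Since $\av{\sigma_y}\le C\rho^{-1/8}$, we conclude that
\begin{equation}\label{harn}
I(b,Q)\le C\big(\av{\sigma_y\mid b^+}/\av{\sigma_y}-1\big).
\end{equation}

\paragraph{Step 4: conformal radii.}
Let $\Omega$ and $\Omega_b$ be the components of $y$ among the free sites, before and after freezing $b$, viewed as domains in the isoradial embedding. Both are simply connected, because $b$ meets $K$. After division by $R$, these pointed domains lie in a family that is precompact in the Carath\'eodory topology, for $R/r\le B$. By (F2), the ratio in \eqref{harn} equals $(\rad(y,\Omega)/\rad(y,\Omega_b))^{1/8}+o(1)$ as $r\to\infty$, uniformly in $K$.

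The logarithm of $\rad(y,\Omega)/\rad(y,\Omega_b)$ is the expectation of the Green's function $G_\Omega(\cdot,y)$ at the point where a Brownian motion started from $y$ leaves $\Omega_b$. By Beurling's estimate, $G_\Omega(\cdot,y)\le C(r/R)^{1/2}$ on $b$. Whenever the Brownian motion is in one of the squares $b$, it leaves $\Omega$ within distance $10r$ with probability at least $c$. So the expected number of squares that it visits is bounded. Therefore
\[
\sum_bI(b,Q(y,\rho))\le C(r/R)^{1/2}+o(1).
\]
There are $O((R/r)^{1/4})$ good points and $O((R/r)^2)$ squares $b$. Summing \eqref{sub} proves Proposition \ref{edge}. \qed

\section{Partition functions on tori}

Put $S_l=\sinh2J_l$ and $x_l=e^{-2J_l}$ for the three couplings of the triangular model, and
\[
P(k)=\mathfrak m^2+S_1(1-\cos k_1)+S_2(1-\cos k_2)+S_3(1-\cos(k_1\pm k_2)),\qquad
\mathfrak m=\frac{1-x_1x_2-x_2x_3-x_3x_1}{2\sqrt{x_1x_2x_3}},
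\]
where the sign is that of the diagonal. The critical surface is $\{\mathfrak m=0\}$. For $\omega\in\mathrm{Hom}(\Gamma,\pm1)$, with $1$ the trivial character, let
\[
\Pi_1=Z^1-\sum_{\alpha\ne1}Z^\alpha,\qquad\Pi_\omega=\sum_\alpha Z^\alpha-2Z^\omega\quad(\omega\ne1).
\]
The exact solution \cite{Hou,CD} states that $\Pi_\omega^2$ is the product of $P(k)$ over the $k$ with $e^{ik\cdot\gamma}=\omega(\gamma)$ for all $\gamma\in\Gamma$, up to a factor independent of $\omega$. Label $\omega$ by its values on the two periods. We define
\[
\Theta^0=\frac{\Pi_{++}}{\Pi_{+-}}\bigg|_{u=0},\qquad
\Theta^1=\frac{\Pi_{-+}}{\Pi_{--}}\bigg|_{u=0},\qquad
\Theta^2=\frac{\Pi_{-+}}{\Pi_{--}}\bigg|_{u=1/2}.
\]

At criticality $\Pi_1=0$, so each other $\Pi_\omega$ is twice a sum of two of the $Z^\alpha$. The ratio $Z^\alpha/Z^1$ is at least the FK probability that no open cycle winds around the torus. This is bounded below by RSW estimates \cite{DLM}, which proves (a).

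For fixed $k_1$, write $P(k)=c(k_1)|1-w(k_1)e^{ik_2}|^2$ with $|w|\le1$. Taking the product over $k_2$ gives
\[
\bigg|\frac{\Pi_{\omega_1+}}{\Pi_{\omega_1-}}\bigg|=\prod_{e^{iNk_1}=\omega_1}\bigg|\frac{1-y(k_1)}{1+y(k_1)}\bigg|,\qquad y(k_1)=w(k_1)^{vN}e^{-iNuk_1}.
\]
At $J^\tau$ we have $P(k)=|k_2-\tau k_1|^2/(2\Im\tau)+O(|k|^4)$. So $\log w=-i\bar\tau k_1+O(k_1^2)$ for small $k_1>0$, and $w(-k_1)=\overline{w(k_1)}$. Moreover $|w|\le e^{-c|k_1|}$. At $\mathfrak m=0$, the derivatives of $w$ with respect to the $S_l$ are $O(|k_1|)$. By dominated convergence, together with the one-sided derivatives in $\tau$,
\[
\frac{\Pi_{-+}}{\Pi_{--}}\to\prod_{n\ge0}\bigg|\frac{1-q^{2n+1}}{1+q^{2n+1}}\bigg|^2,\qquad q=e^{i\pi(v\tau+u)}.
\]
The logarithm of the limit is $-4\Re q+O(|q|^2)$. For $v$ large, the two values $u=0,\frac12$ thus give a local diffeomorphism $f$. Since $\Theta^0=0$ at criticality, this proves (b).

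The factors with $k_1\ne0$ are smooth functions of $\mathfrak m^2$ and of the $S_l$. At $\mathfrak m=0$ their products have derivatives bounded uniformly in $N$. In $\Theta^0$ these factors converge to a non-zero product. The remaining factor, $k_1=0$, is $\tanh(vN\gamma_0/2)$, where $\gamma_0=c\,\mathfrak m+O(\mathfrak m^2)$ with $c\ne0$; it changes sign because $\Pi_1$ is analytic in the couplings. This proves (c). \qed

\end{document}
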